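# The Euler limit of the Boltzmann equation on a half line: shocks and characteristic Knudsen layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hard sphere Boltzmann equation on a half line, with a prescribed distribution of incoming particles. The data have small total variation and are close to a Maxwellian of arbitrary Mach number. This includes the values $0$ and $\pm1$, at which the boundary is characteristic. We prove $BV$ bounds and $L^1$ stability estimates that are uniform in time and in the Knudsen number. As the Knudsen number vanishes, the whole family of solutions converges, for all times, to an entropy solution of the compressible Euler equations. Shocks may form, interact and hit the boundary. The trace of the limit is joined to the incoming datum by a Knudsen layer and a possibly trivial stationary jump. For fixed Knudsen number, the solution converges to a Knudsen layer as $t\to+\infty$.

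**Key words:** Boltzmann equation, hydrodynamic limit, characteristic boundary, Knudsen layer, singular ordinary differential equation.

## 1 Introduction

This paper deals with the initial-boundary value problem
$$
\partial_tF+\xi_1\partial_xF=\frac1\varepsilon Q(F,F),\qquad F(0,x,\cdot)=M[u_0(x)],\qquad F(t,0,\xi)=F_b(t,\xi)\ \text{ for }\xi_1>0. \tag{1.1}
$$
Here $t,x>0$, $\xi\in\mathbb R^3$, $Q$ is the hard sphere collision operator and $\varepsilon$ is the Knudsen number. The Maxwellian $M[u]$ has density $\rho$, velocity $(v,0,0)$ and temperature $\vartheta$, and $u=(\rho,\rho v,\rho(v^2+3\vartheta)/2)$. When $F_b$ is a Maxwellian, (1.1) is the classical model of evaporation and condensation [26]. The formal limit as $\varepsilon\to0^+$ is the Euler system
$$
u_t+\mathbf f(u)_x=0,\qquad \mathbf h(u)_t+\mathbf q(u)_x\le0, \tag{1.2}
$$
with $\mathbf h=\int M\log M\,d\xi$ and $\mathbf q=\int\xi_1M\log M\,d\xi$. Its characteristic speeds are $v$ and $v\pm\sqrt{5\vartheta/3}$.

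After rescaling, the steady solutions of (1.1) satisfy
$$
\frac{dF}{dx}=\frac1{\xi_1}Q(F,F). \tag{1.3}
$$
This is an infinite dimensional relative of the singular ordinary differential equation studied by Bianchini and Spinolo [7], with $\xi_1$ in the role of the vanishing denominator. We call *Knudsen layer* a bounded solution of (1.3) on $x>0$ that converges to a Maxwellian as $x\to+\infty$.

The invariant manifolds of [7] were built to describe the limit of a dissipative approximation at a characteristic boundary. That description is carried out in [6, 8], taking convergence and small total variation for granted. The limit depends on the dissipation mechanism [15]. For a gas, the boundary condition for (1.2) should therefore be derived from (1.1). Three questions arise: does the total variation stay bounded, do the solutions converge, and which boundary condition does the limit satisfy?

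For viscous approximations, the basic result is the theorem of Bianchini and Bressan [5] on the Cauchy problem with identity viscosity. See [2] for the problem with boundary and [19] for commuting viscosity matrices. Ancona, Marson and Spinolo [3] use front tracking to construct solutions that satisfy the boundary condition dictated by a physical viscosity. Inviscid limits of the barotropic Navier-Stokes equations to $BV$ solutions are obtained in [12] and, with outflow, in [24].

For the Boltzmann equation, the Euler limit is classical before shocks form [25, 10]; see [18] for a half space with specular reflection. On the whole line, it is known for non interacting shocks [30] and for Riemann solutions [20, 13]. The linearization of (1.3) is analyzed in [4, 14]. Small nonlinear layers are constructed in [27] for Mach numbers other than $0,\pm1$, and their stability is proved in [28] for supersonic condensation. Liu and Yu [23] describe the steady solutions near the characteristic values by means of invariant manifolds. We know of no result on the limit of (1.1) that allows for both shocks and a boundary.

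We answer the three questions for data of small total variation. Fix a state $u_*$ with positive density and temperature, and put
$$
M_*=M[u_*],\qquad \|F\|_{M_*}=\operatorname{ess\,sup}_\xi\,(1+|\xi|)^3M_*^{-1/2}|F|.
$$
For boundary data, the supremum is taken over $\xi_1>0$ and the total variation is computed in this norm.

**Theorem 1.1.** *For every $u_*$ there are $\delta_*,C>0$ with the following property. Let $F_b\ge0$ be even in $\xi_2$ and $\xi_3$, and let*
$$
\delta_0:=\sup|u_0-u_*|+\mathrm{TotVar}\,u_0+\sup\|F_b-M_*\|_{M_*}+\mathrm{TotVar}\,F_b\le\delta_* .
$$
*Then, for every $\varepsilon>0$, (1.1) has a unique global mild solution $F^\varepsilon$ with $\|F^\varepsilon-M_*\|_{M_*}\le C\delta_0$. Moreover:*

1. *There is a function $u^\varepsilon$ such that, for all $t,t'\ge0$,*
$$
\mathrm{TotVar}\,u^\varepsilon(t)\le C\delta_0,\qquad \|u^\varepsilon(t)-u^\varepsilon(t')\|_{L^1}\le C\delta_0|t-t'|,\qquad \int_0^\infty\|F^\varepsilon(t)-M[u^\varepsilon(t)]\|_{M_*}dx\le C\delta_0\varepsilon .
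$$
2. *Two such solutions satisfy*
$$
\int_0^\infty\|F^\varepsilon(t)-\tilde F^\varepsilon(t)\|_{M_*}dx\le C\Big(\|u_0-\tilde u_0\|_{L^1}+\int_0^t\|F_b-\tilde F_b\|_{M_*}dt'+\delta_*\varepsilon\Big).
$$
3. *As $\varepsilon\to0^+$, the whole family $u^\varepsilon$ converges in $L^1_{loc}$, locally uniformly in time, to a solution $u$ of (1.2) with initial datum $u_0$.*
4. *For almost every $t$ there is a Knudsen layer with incoming datum $F_b(t)$ whose end state $M[u_\infty]$ satisfies $|u_\infty-u_*|\le C\delta_0$ and*
$$
\mathbf f(u(t,0^+))=\mathbf f(u_\infty),\qquad \mathbf q(u(t,0^+))\le\mathbf q(u_\infty). \tag{1.4}
$$
5. *For fixed $\varepsilon$, $F^\varepsilon(t,\varepsilon x)$ converges as $t\to+\infty$, locally uniformly in $x\geq0$, to a Knudsen layer with incoming datum $F_b(+\infty)$.*

Condition (1.4) is the kinetic counterpart of the boundary condition in [3]. If no characteristic speed vanishes at $u_*$, it reduces to $u(t,0^+)=u_\infty$. We do not treat reflecting walls or flows with tangential velocity.

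The proof has three main ingredients.

First, a local average of the conserved quantities solves a nonlocal conservation law, up to a term concentrated near the boundary. We separate the wave families with the spectral projections of the linearized *flux* operator. The derivative of a travelling wave is an eigenfunction of this operator, so the splitting is exact on travelling waves. This replaces the center manifold decomposition of [5].

Second, we measure waves by an integral of local Hilbert norms, which requires no maximum principle. The resulting estimates are modelled on the length, area and transversal functionals of [5]. The area estimate is obtained from an antisymmetric function of two points, an idea that goes back to Karlin and McGregor [21].

Third, at the boundary we subtract the quickly decaying part of the layer and keep its slow part, in the spirit of the splitting in [7]. The time that a perturbation spends near the boundary is then bounded by a compactness argument and a Liouville theorem.

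Section 2 contains the hypotheses and the main estimate, Theorem 2.1. In Section 3 we reduce the problem to three scalar equations, and in Section 4 we prove Theorem 2.1. Section 5 is devoted to the limit $\varepsilon\to0^+$ and to the proof of a technical result, Lemma 3.1.

### 1.1 A toy model

Let $g_t+q_x=0$ be a scalar conservation law. Let $|g|$ and $\langle g,q\rangle$ denote the norm and the scalar product in an exponentially weighted $L^2$ space centered at $(t,x)$. If $a^\perp$ is the component of $a$ orthogonal to $g$, then
$$
\partial_t|g|+\partial_x\frac{\langle g,q\rangle}{|g|}=\frac{\langle g_x^\perp,q^\perp\rangle}{|g|}.
$$
For $q=\lambda g-bg_x$ the right hand side is $-b|g_x^\perp|^2/|g|$. This dissipation survives small nonlocal perturbations of $q$, which destroy the maximum principle. If $g$ is the derivative of a travelling wave, then $q=\sigma g$ and the right hand side vanishes, whatever the law relating $q$ to $g$. Lemma 4.1 combines these two facts.

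## 2 Hypotheses

**Hypothesis 1.** All distribution functions are even in $\xi_2$ and in $\xi_3$.

We rescale $(t,x)$ by $\varepsilon$ and write $F=M_*+M_*^{1/2}f$. We obtain
$$
f_t+\xi_1f_x+Lf=\Gamma(f,f),\qquad f(0)=f_0,\qquad f(t,0,\xi)=f_b(t,\xi)\ \text{ for }\xi_1>0. \tag{2.1}
$$
Let $\|f\|=\operatorname{ess\,sup}(1+|\xi|)^3|f|$. We use the following classical consequences of Grad's estimates (see [16, Ch. 3] and [17]).

- **(C1)** $L=\nu-K$, where $\nu$ is comparable to $1+|\xi|$ and $K$ is bounded and symmetric on $L^2$. If $P$ is the orthogonal projection on the three dimensional space $\ker L$ and $P^\perp=1-P$, then $\int fLf\ge c\int\nu|P^\perp f|^2$.
- **(C2)** In the operator norm induced by $\|\cdot\|$, $K$ is a limit of finite sums of operators $f\mapsto a\int bf\,d\xi$ with $a,b\in C_c^\infty$. The same is true of $P$.
- **(C3)** $\Gamma$ is symmetric, $P\Gamma=0$ and $\|\nu^{-1}\Gamma(f,g)\|\le C\|f\|\|g\|$.

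The eigenvalues $\lambda_1<\lambda_2<\lambda_3$ of $A=P\xi_1P$ are the characteristic speeds at $u_*$. We identify $\ker L$ with $\mathbb R^3$ through an orthonormal eigenbasis $r_1,r_2,r_3$. For small $u\in\ker L$, we write $\mathcal M(u)$ for the perturbation that corresponds to a Maxwellian and satisfies $P\mathcal M(u)=u$.

For functions on $\mathbb R_+$ put
$$
\|a\|_1=\sum_{l\ge0}\sup_{[l,l+1]}\|a\|,\qquad \mathrm{Osc}\,a=\sum_{l\ge0}\ \sup_{y,y'\in[l,l+2]}\|a(y)-a(y')\| .
$$
We allow non Maxwellian initial data, because we shall need to restart the evolution.

**Hypothesis 2.** The *size* of the data,
$$
\delta_0=\sup\|f_0\|+\sup\|f_b\|+\mathrm{Osc}\,Pf_0+\mathrm{Osc}\,f_b+\|f_0-\mathcal M(Pf_0)\|_1,
$$
is sufficiently small.

Small solutions are constructed locally in time by contraction along characteristics. They depend smoothly on the data, and $\sup\|f\|$ grows at most by a fixed factor in unit time. If the data are nonnegative, then $F\geq 0$ and the local $H$-theorem holds [11, 16].

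**Theorem 2.1.** *Under Hypotheses 1 and 2, (2.1) has a global solution with $\sup\|f\|\le C\delta_0$. There is a smooth function $\bar U$ such that, for all $t\geq 0$,*
$$
\|\bar U_x(t)\|_{L^1}+\|\bar U_t(t)\|_{L^1}+\|f(t)-\mathcal M(\bar U(t))\|_1\le C\delta_0. \tag{2.2}
$$
*Two solutions satisfy*
$$
\|f(t)-\tilde f(t)\|_1\le C\big(\|f_0-\tilde f_0\|_1+\|(f_b-\tilde f_b)1_{[0,t]}\|_1\big). \tag{2.3}
$$
*As $t\to+\infty$, $f(t)$ converges locally uniformly to a Knudsen layer with incoming datum $f_b(+\infty)$.*

By (2.2), $f(t)$ is again an initial datum of size $O(\delta_0)$.

## 3 Reduction to scalar equations

### 3.1 Notations and preliminary results

Write $z=(t,x)$, $|z|=|t|+|x|$ and $\nabla=(\partial_t,\partial_x)$. We fix $T\ge1$, and functions are defined for $t\le T$. In Sections 3 and 4 we assume that $f$ exists up to time $T$ and that $\delta_0+\sup\|f\|\le\delta$.

Small constants are chosen in the order $\gamma,\theta,\alpha,s,\delta$. We decrease $\theta$ finitely many times before choosing $\alpha$, and we set $\alpha_0=\alpha/8$. The symbol $\lesssim$ hides constants that do not depend on $T$, $s$, $\delta$ or the data. The integer $k$ in $\partial_x^k$ ranges from $0$ to $3$.

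For a function $a$ with values in a normed space we define
$$
[a](z)=\operatorname*{ess\,sup}_{t'\le t}e^{-\theta|z-z'|}|a(z')|,\qquad \{a\}(z)=\int_{t'\le t}e^{-\theta|z-z'|}|a(z')|\,dz',
$$
$$
|a|_r^2(z)=\int_{t'\le t}e^{-2r|z-z'|}|a(z')|^2dz',\qquad \|a\|_{r,r'}^2(t)=\int_{t'\le t}e^{2r(t'-t)+2r'x'}|a(z')|^2dz'.
$$
We call $|a|_r$ a *window norm*. It satisfies
$$
|a|_r(z')\le e^{r|z-z'|}|a|_r(z)\qquad\text{if }t'\le t. \tag{3.1}
$$
On $\Omega=[0,T]\times\mathbb R_+$ we set
$$
|||e|||=\iint_\Omega e+\sup_{0\le t\le T}\int_0^\infty e\,dx,\qquad B[a]=\iint_\Omega e^{-\alpha_0x}|a|_{\alpha/2}.
$$

A linear operator is *local* if it is causal and uniformly bounded for the norms $\|\cdot\|_{r,r'}$ with $0\le r\le\theta$ and $|r'|\le\theta$. Local operators form a Banach algebra. After halving $\theta$, it contains the operators with $|\mathcal Aa|\lesssim\{a\}$. It also contains the *multipliers*, namely the translation invariant operators whose symbol is bounded and analytic on
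$$
\mathbb S_\theta=\{(\mu,\zeta):\ \mathrm{Re}\,\mu\ge-\theta,\ |\mathrm{Re}\,\zeta|\le\theta\}.
$$
Here $\mu$ stands for $\partial_t$ and $\zeta$ for $\partial_x$. Splitting $a$ at $x'=x$ shows that a local operator satisfies $|\mathcal Aa|_r\le\sqrt2\,\|\mathcal A\|\,|a|_r$ for $r\le\theta$.

Let
$$
\mathcal Gg(t,x,\xi)=\int_0^\infty e^{-\nu\tau}g(t-\tau,x-\xi_1\tau,\xi)\,d\tau .
$$
For small $\theta$ we have $\|\mathcal G(\nu g)\|\lesssim[g]$. The next lemma, proved in Section 5.3, says that the linear problem becomes exponentially stable when one damps the macroscopic part. A damping of this kind is also used in [27].

**Lemma 3.1.** *For every small $\gamma>0$ there are $\theta>0$ and $\phi\in C_c^\infty((0,1)\times(-1,1))$, with $\int\phi=1$, such that the following holds. Let $\mathcal O$ be $\mathbb R$ or $\mathbb R_+$, and let $\mathcal C$ be the identity or the convolution with $\phi*\phi$. If $\iota$ is supported in $\{x\in\mathcal O\}$ and $[\iota]<\infty$, the equation*
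$$
f=1_{\mathcal O}\,\mathcal G(Kf-\gamma\,\mathcal CPf)+\iota
$$
*has a unique solution with $[f]<\infty$, and $[f]\lesssim[\iota]$.*

For uniformly small $y$ and $\iota$, Lemma 3.1 and (C3) give by contraction a unique small solution $f=\mathcal U_{\mathcal O}[y,\iota]$ of
$$
f=1_{\mathcal O}\,\mathcal G\big(Kf+\Gamma(f,f)-\gamma\,\phi*\phi*Pf+\gamma y\big)+\iota .
$$
The map $\mathcal U_{\mathcal O}$ is smooth. It commutes with time translations, and $\mathcal U_{\mathbb R}$ also commutes with space translations. Differentiating the equation gives
$$
\|D\mathcal U_{\mathcal O}(a)\|\lesssim[a],\qquad \|D^2\mathcal U_{\mathcal O}(a,a')\|\lesssim[a][a']. \tag{3.2}
$$
We write $\mathcal R_+=D_y\mathcal U_{\mathbb R_+}[0,0]$. On the whole plane we put
$$
\hat R=(1-\mathcal G(K-\gamma P))^{-1},\qquad R=\hat R\mathcal G,\qquad \chi=\gamma PRP,\qquad \Theta=\gamma P\xi_1P^\perp RP .
$$
Thus $R$ is the inverse of $\partial_t+\xi_1\partial_x+L+\gamma P$.

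### 3.2 First change of variables

Extend $f$ by $f_0$ for $t<0$ and by $0$ for $x<0$. Define $\iota_+$ and $\iota$ by
$$
f=1_{\mathbb R_+}\mathcal G(Kf+\Gamma(f,f))+\iota_+=\mathcal G(Kf+\Gamma(f,f))+\iota. \tag{3.3}
$$
The term $\iota_+$ depends only on the data. For $t\le0$ it is a function of $x$. For $t>0$ it solves $(\partial_t+\xi_1\partial_x+\nu)\iota_+=0$ on $x>0$, with incoming value $f_b$. The difference $\iota-\iota_+$ is supported in $x<0$ and is bounded by $Ce^{-\theta|x|}[f](t,0)$.

Set $U=\phi*Pf$ and $\bar U=\phi*U$. Then $U=0$ for $x<-1$, and
$$
f=\mathcal U_{\mathbb R_+}[\bar U,\iota_+]=\mathcal U_{\mathbb R}[\bar U,\iota]. \tag{3.4}
$$
From (3.3) we also get
$$
f=\gamma RPf+R\Gamma(f,f)+\hat R\iota,\qquad \partial_tPf+\partial_xP\xi_1f=P(\partial_t+\xi_1\partial_x+\nu)\iota .
$$
Insert the first identity in $P\xi_1f=APf+P\xi_1P^\perp f$ and convolve with $\phi$. With $f^\sharp=\mathcal U_{\mathbb R}[\bar U,0]$, the result is
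$$
U_t+\partial_x\mathcal F[U]=E,\qquad \mathcal F[U]=(A+\Theta)U+\phi*P\xi_1P^\perp R\Gamma(f^\sharp,f^\sharp), \tag{3.5}
$$
$$
E=\phi*P(\partial_t+\xi_1\partial_x+\nu)\iota-\partial_x\phi*P\xi_1P^\perp\big(\hat R\iota+R\Gamma(f,f)-R\Gamma(f^\sharp,f^\sharp)\big).
$$
The map $\mathcal F$ commutes with all translations. Its differential is $J=A+\Theta+\mathcal V[U]$. A prime on an operator denotes its derivative with respect to $U$. Since $\phi$ appears on both sides of $\mathcal V$, (3.2) gives
$$
|\partial_x^k\mathcal VH|\lesssim\delta\{H\},\qquad |\partial_x^k\mathcal V'(a)H|\lesssim\{a\}\{H\}. \tag{3.6}
$$

A *data density* is a function $\mathfrak a=e^{-\theta t_+}a_0(x)+e^{-\theta|x|}a_1(t)$ with $a_i>0$ and $|a_i'|\le a_i$. Its *size* is $\mathcal D=\int a_0+\int a_1$.

**Definition 3.1.** An *admissible variation* with data density $\mathfrak a$ is a bounded smooth function $H$ that vanishes for $x<-1$, satisfies $|H|\lesssim\mathfrak a$ for $t\le0$, and obeys
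$$
H_t+\partial_xJH=S_H,\qquad |\partial_x^kS_H|\lesssim\big(e^{-\theta|x|}+\delta e^{-\theta t_+}\big)\{H\}+\mathfrak a, \tag{3.7}
$$
$$
\big|\nabla^l\big(H-\phi*P\mathcal R_+\phi*H\big)\big|\lesssim\delta\{H\}+\mathfrak a,\qquad l=0,1. \tag{3.8}
$$

By (3.8), an admissible variation satisfies, for $\alpha/4\le r\le\alpha$,
$$
|H|+|\nabla H|\lesssim\{H\}+\mathfrak a\lesssim|H|_\alpha+\mathfrak a,\qquad |H|_r(z)\lesssim\int_{t'\le t}e^{-r|z-z'|}(|H|+\mathfrak a)\,dz'. \tag{3.9}
$$
In particular, by Gronwall's lemma $\|H(t)\|_{L^1}$ is locally bounded in time. We shall use (3.9) freely to pass between $|H|$ and its window norms.

**Proposition 3.1.**

1. *If the data depend differentiably on a parameter, the derivative $\dot U$ is an admissible variation with $\mathcal D\lesssim\|\dot f_0\|_1+\|\dot f_b\|_1$. Also, $\|\dot f\|\lesssim\{\dot U\}+\mathfrak a$.*
2. *$U_t$ is an admissible variation with $\mathcal D\lesssim\delta_0$.*
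3. *Let $\delta_1=\delta_0+B[U_t]$. Then $E=E^b+E^0$, where $|\partial_x^kE^0|$ is bounded by a data density of size $O(\delta_1)$ and*
$$
|\partial_x^kE^b|\lesssim\delta_1e^{-\theta|x|},\qquad |\partial_x^kE^b_t|\lesssim e^{-\theta|x|}\ell(t),\qquad \sup\ell+\int_0^T\ell\lesssim\delta_1 .
$$

*Proof.* Constant Maxwellians solve $f=\mathcal G(Kf+\Gamma(f,f))$. Comparing $f_0$ with $\mathcal M(Pf_0(x))$, we find
$$
\|\iota_+\|\lesssim e^{-\theta t_+}a_0(x)+\delta_0e^{-\theta|x|}, \tag{3.10}
$$
where $a_0$ is a slowly varying majorant of $\sup_ye^{-\theta|x-y|}\|f_0(y)-\mathcal M(Pf_0(x))\|$. By Hypothesis 2, $\int a_0\lesssim\delta_0$. In particular $[\iota]\lesssim\delta(e^{-\theta|x|}+e^{-\theta t_+})$.

By (3.4), $E$ is a sum of derivatives of $\phi$ convolved with smooth functions of $(\bar U,\iota)$ that vanish when $\iota=0$. Denote by $\Delta$ a derivative with respect to a parameter, or a time increment with step in $(0,1)$. By (3.2), these functions are bounded by $C[\iota]$, and their variations by $C[\Delta\iota]+C[\iota][\Delta\bar U]$. Moreover
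$$
\|\Delta f\|\lesssim[\Delta\bar U]+[\Delta\iota_+],\qquad \|\Delta\iota\|\lesssim\|\Delta\iota_+\|+e^{-\theta|x|}[\Delta f](t,0).
$$
Finally, $U-\phi*P\mathcal R_+\bar U$ is the convolution of $\phi$ with a function whose variation is bounded by $C\delta[\Delta\bar U]+C[\Delta\iota_+]$.

For a parameter, $[\dot{\bar U}]\lesssim\{\dot U\}$ and $\dot\iota_+$ is bounded by a data density of the stated size. This proves 1.

For a time increment, $[\Delta\bar U]\lesssim\{U_t\}$. The increment $\Delta\iota_+$ vanishes for $t\le0$. If both backward characteristics reach the boundary at positive times, it is a damped increment of $f_b$. Otherwise both terms are $O(e^{-\theta t}(a_0+\delta_0e^{-\theta x}))$. Hence $\Delta\iota_+$ is bounded by a data density of size $O(\delta_0)$. Since $\int\phi_t\,dt=0$, a convolution with $\phi_t$ or with its derivatives is controlled by such increments. This proves 2, with $S_H=E_t$.

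For 3, note that $[f](t,0)\lesssim\{U\}(t,0)+\delta_0\lesssim\delta_1$, as one sees by integrating $U_t$ in time. Therefore $|\partial_x^kE|\lesssim\delta_1e^{-\theta|x|}+e^{-\theta t_+}a_0(x)$. Take $E^b=\psi(x-t)E$, where $\psi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. On the support of $E^b$ we have $e^{-\theta t_+}\lesssim e^{-\theta x_+}$. On the supports of $E^0$ and of $\psi'(x-t)$ we have $e^{-\theta|x|}\le e^{-\theta(|x|+t_+)/2}$. The claims follow from these remarks and from (3.7) for $U_t$. ∎

### 3.3 Second change of variables

**Lemma 3.2.** *For $\gamma$ and $\theta$ small, the following holds on $\mathbb S_\theta$. We have $|\Theta|\le C\sqrt\gamma$, with $C$ independent of $\gamma$. If $j_i$ is the eigenvalue of $A+\Theta$ close to $\lambda_i$, there are a constant $b_i>0$ and analytic symbols $\beta_i,Y_i$ such that*
$$
j_i-Y_i\,(\mu+\zeta j_i)=\lambda_i-\beta_i\zeta,\qquad |\beta_i-b_i|\le b_i/10,\qquad \beta_i(0,0)=b_i,\qquad |Y_i|\lesssim1+|\zeta|. \tag{3.11}
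$$
*With $\Lambda_i=1-\zeta Y_i$, the symbols $\Lambda_i^{-1}$ and $\Lambda_i^{-1}Y_i$ are bounded. Moreover, for every $r>0$ there is $\eta>0$ such that $(1-\chi)^{-1}$ is bounded on $\mathbb S_\eta\cap\{|\mu|+|\zeta|\ge r\}$.*

*Proof.* If $\theta\le c\gamma$, then by (C1)
$$
\mathrm{Re}\,\langle(\mu+\zeta\xi_1+L+\gamma P)f,f\rangle_{L^2}\ge c\big(\gamma|Pf|^2+\|P^\perp f\|_{L^2}^2\big).
$$
Hence $R$ is bounded and analytic, and $|\Theta|\le C\sqrt\gamma$. We have $\Theta(\mu,0)=0$ and $\partial_\zeta\Theta(0,0)=-P\xi_1P^\perp L^{-1}P^\perp\xi_1P$. Dropping the index $i$, it follows that $j=\lambda-\zeta\tilde b$, with $\tilde b$ bounded and
$$
b:=\tilde b(0,0)=\langle L^{-1}(\xi_1-\lambda)r_i,(\xi_1-\lambda)r_i\rangle_{L^2}>0 .
$$

Let $\mathrm{Re}\,\mu\ge0$ and $\mathrm{Re}\,\zeta=0$. If $\chi u=u$, then $f=\gamma Ru$ solves $(\mu+\zeta\xi_1+L)f=0$. Taking the scalar product with $f$ gives $Lf=0$. Hence $(\mu+\zeta\xi_1)f=0$, and $u=0$ unless $\mu=\zeta=0$. By dominated convergence, $(\mu+\zeta\xi_1+\nu)^{-1}P\to0$ as $|\mu|+|\zeta|\to\infty$, so $\chi\to0$ at infinity. Since $\chi$ is uniformly Lipschitz, the last assertion follows.

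Applying $P$ to the equation for $\gamma RP$ gives
$$
\mu+\zeta(A+\Theta)=(\gamma+\mu+\zeta A)(1-\chi).
$$
So, for small $\theta$, the eigenvalue $d=\mu+\zeta j$ satisfies $|d|\ge c(r)>0$ where $|\mu|+|\zeta|\ge r$. Choose $r$ so that $|\tilde b-b|\le b/100$ where $|\mu|+|\zeta|<r$. In that region $\mathrm{Re}\,d\ge-C\theta$. Now take $\gamma_1\ll c(r)$, then $\theta\ll\gamma_1$, and set
$$
\beta=b+\frac{\gamma_1(\tilde b-b)}{\gamma_1+d},\qquad Y=-\frac{\zeta(\tilde b-b)}{\gamma_1+d}.
$$
Then (3.11) holds. Put $\pi=\gamma_1+\mu+\lambda\zeta-b\zeta^2$. One computes
$$
\Lambda^{-1}=1-\zeta^2(\tilde b-b)/\pi,\qquad \Lambda^{-1}Y=-\zeta(\tilde b-b)/\pi .
$$
Both are bounded, because $\mathrm{Re}\,\pi\ge\gamma_1/2+b(\mathrm{Im}\,\zeta)^2$. ∎

Consider operators $\mathcal A=\mathcal A_0+\mathcal A_1[U]$, where $\mathcal A_0$ is a multiplier, $\partial_x^k\mathcal A_1$ is local with norm $O(\delta)$, and
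$$
\|\partial_x^k\mathcal A'(a)h\|_{r_1+r_2,\,r_1'+r_2'}\lesssim\|a\|_{r_1,r_1'}\|h\|_{r_2,r_2'} \tag{3.12}
$$
for exponents of modulus at most $\theta/2$. We also require covariance under translations, so that $[\partial_t,\mathcal A]=\mathcal A'(U_t)$ and $[\partial_x,\mathcal A]=\mathcal A'(U_x)$. Splitting $a$ and $h$ at $x'=x$ turns (3.12) into
$$
|\partial_x^k\mathcal A'(a)h|_\alpha\lesssim|a|_{\alpha/2}|h|_{\alpha/2}. \tag{3.13}
$$
By (3.6), $J$ belongs to this class. The class is closed under sums, products and convergent Neumann series.

Since $\|J-A\|\le C\sqrt\gamma+O(\delta)$, the Riesz projection $\Pi_i$ of $J$ associated with a circle around $\lambda_i$ is in the class. Let $P_i$ be the projection on $r_i$, and put $\mathcal T=\sum_iP_i\Pi_i$. This operator is close to the identity and satisfies $\mathcal T\Pi_i=P_i\mathcal T$. Therefore
$$
\mathcal TJ\mathcal T^{-1}=\Sigma=\mathrm{diag}(\Sigma_1,\Sigma_2,\Sigma_3),\qquad \Sigma_i=j_i+\mathcal V_i[U],
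$$
with $\Sigma_i$ in the class. We denote by $\mathcal T_0$ the multiplier part of $\mathcal T$, which is the identity at $\zeta=0$. We take $\gamma$ so small that $\Sigma_i$ is invertible when $\lambda_i\ne0$. By (3.11),
$$
\Sigma_i-Y_i(\partial_t+\partial_x\Sigma_i)=\lambda_i-\beta_i\partial_x+\Lambda_i\mathcal V_i. \tag{3.14}
$$
If $H$ is an admissible variation, then $g=\mathcal TH$ satisfies
$$
g_t+\partial_x\Sigma g=\mathcal TS_H+\mathcal T'(U_t)H+\mathcal T'(U_x)JH. \tag{3.15}
$$

### 3.4 Removing the boundary layer

The function $U_x$ is not an admissible variation. Indeed $JU_x+U_t=E$, and $E^b$ persists in time. We correct it as follows.

For $\alpha$ small and $-2\alpha_0\le\mathrm{Re}\,\zeta\le-\alpha_0$, we have $|\lambda_i-\beta_i\zeta|\ge0.9\,b_i|\zeta|\gtrsim1+|\zeta|$. A Neumann series therefore solves
$$
(\lambda_i-\beta_i\partial_x+\Lambda_i\mathcal V_i)\,\mathbf c_i=\Lambda_i(\mathcal TE^b)_i \tag{3.16}
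$$
simultaneously in all the norms $\|\cdot\|_{r,r'}$ with $\alpha/4\le r\le\alpha/2$ and $\alpha_0\le r'\le2\alpha_0$, with a gain of one $x$ derivative. This gives $\|\mathbf c\|_{\alpha/4,2\alpha_0}\lesssim\delta_1$. Differentiating (3.16) in $t$ and using (3.12), we get
$$
\|\mathbf c_t\|_{\alpha/2,\alpha_0}+\|\mathbf c_{tx}\|_{\alpha/2,\alpha_0}\lesssim\sum_k\|\partial_x^kE^b_t\|_{\alpha/2,\alpha_0}+\delta_1\|U_t\|_{\alpha/4,-\alpha_0}.
$$
We have $|a|_{\alpha/2}\le e^{-\alpha_0x}\|a\|_{\alpha/2,\alpha_0}$. Hence Proposition 3.1 and (3.9) yield, on $\Omega$ and for $\delta_1\le1$,
$$
|\mathbf c|_{\alpha/2}\lesssim\delta_1e^{-\alpha_0x},\qquad |||\,|\mathbf c_t|_{\alpha/2}+|\mathbf c_{tx}|_{\alpha/2}|||\lesssim\delta_1. \tag{3.17}
$$

Define
$$
\mathbf v=\mathcal TU_x-\mathbf c,\qquad \mathbf w=\mathcal TU_t,\qquad \mathbf e=\mathcal TE^0-\Lambda^{-1}Y\mathbf c_t .
$$
By (3.14) and (3.16), $\Sigma\mathbf c=\mathcal TE^b+\Lambda^{-1}Y\mathbf c_t$. Consequently
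$$
\Sigma\mathbf v+\mathbf w=\mathbf e,\qquad |||\,|\mathbf e|_{\alpha/2}|||\lesssim\delta_1, \tag{3.18}
$$
$$
\mathbf v_t+\partial_x\Sigma\mathbf v=\mathcal T'(U_t)U_x-\mathcal T'(U_x)U_t+\partial_x\mathcal TE^0-\Lambda^{-1}\mathbf c_t. \tag{3.19}
$$
No persistent source is left in (3.19).

## 4 A priori estimates

### 4.1 Analysis of a single wave

By an *$i$-wave* we mean a component $g_i$ of $\mathcal TH$, with $H$ admissible, or the component $\mathbf v_i$. We also allow combinations of these with constant coefficients in a Hilbert space. The *flux* of an $i$-wave $g$ is $q=\Sigma_ig$, and its *source* is $S=g_t+q_x$.

Tensor products are measured in the Hilbert tensor product of the window norms, and $a\wedge b=a\otimes b-b\otimes a$. We set
$$
\Xi_j[g]=\mathbf v_j\otimes q-\Sigma_j\mathbf v_j\otimes g,\qquad I[g]=\sum_j|\Xi_j[g]|_{\alpha/2}+|\mathbf c|_{\alpha/2}|q|_{\alpha/2}+|\mathbf e|_{\alpha/2}|g|_{\alpha/2}.
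$$
The function $I$ is subadditive in $g$.

Let $q^\perp$ be the component of $q$ orthogonal to $g$ for the scalar product of $|\cdot|_\alpha$. Projecting the second factor of $\Xi_j$ gives $|\mathbf v_j|_{\alpha/2}|q^\perp|_\alpha\le|\Xi_j[g]|_{\alpha/2}$. By (3.18) we deduce
$$
|\nabla U|_{\alpha/2}\,|q^\perp|_\alpha\lesssim I[g]. \tag{4.1}
$$

**Lemma 4.1.** *Let $g$ be an $i$-wave. Let $m>0$ be an integrable function on $\Omega$ with $|S|_\alpha+|S_x|_\alpha\le m$ and $|\nabla m|\lesssim m$. Put*
$$
N=(|g|_\alpha^2+m^2)^{1/2},\qquad \Phi=\langle g,q\rangle_\alpha/N .
$$
*For every small $s>0$, if $\delta$ is small enough in terms of $s$, there are a function $D\ge0$ and a constant $c_s>0$ such that*
$$
N_t+\Phi_x\lesssim I[g]+m+\delta D, \tag{4.2}
$$
$$
|\nabla g|_\alpha+|\nabla N|+|\Phi-\lambda_iN|\lesssim\min\{N,\ sN+D\}, \tag{4.3}
$$
$$
\int_0^\infty(N_t+c_sD)\,dx\lesssim\int_0^\infty(I[g]+m)\,dx+|q|_\alpha(t,0). \tag{4.4}
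$$

*Proof.* We drop the indices $i$ and $\alpha$, and we put $W_1=\Lambda\mathcal V$ and $W_2=\partial_x\mathcal V$. By (3.14),
$$
q=\lambda g-\beta g_x+W_1g+YS,\qquad g_t=-jg_x-W_2g+S. \tag{4.5}
$$
Since $\Sigma$ is bounded and $\beta$ is invertible, $|q|\lesssim|g|$ and $|\nabla g|\lesssim N$. Define the bounded scalars
$$
\sigma=\frac{\langle g,q\rangle}{N^2},\qquad \kappa=\frac{\langle g,g_x\rangle}{N^2},\qquad \omega=\frac{\langle g,g_t\rangle}{N^2},
$$
and the remainders $p=q-\sigma g$, $Z=g_x-\kappa g$, $Z'=g_t-\omega g$. Up to errors $O(m)$, these remainders equal $q^\perp$, $g_x^\perp$ and $g_t^\perp$. Integrating by parts against the weight gives $|\kappa|\le\alpha$ and $\omega\ge-\alpha$. Direct differentiation gives
$$
N_t+\Phi_x=\frac{\langle Z,p\rangle}{N}+O(m),\qquad N_x=\kappa N+O(m),\qquad |\sigma_x|\lesssim\frac{|p|+m}{N}. \tag{4.6}
$$
For the last bound we use $\partial_x\langle a,a'\rangle=2\alpha\langle\mathrm{sign}(x'-x)\,a,a'\rangle$.

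*Step 1: dissipation.* Let $\mathcal A$ be a multiplier. We can write
$$
\mathcal A-\mathcal A(\omega,\kappa)=\mathcal A_1\,(\mu-\omega)+\mathcal A_2\,(\zeta-\kappa),
$$
where the divided differences $\mathcal A_1,\mathcal A_2$ are bounded on $\mathbb S_{\theta/2}$ by the Cauchy estimates. Hence $|(\mathcal Ag)^\perp|\le C(|Z|+|Z'|)$, with $C$ independent of $\alpha$.

Put $w=|(W_1g)^\perp|+|(W_2g)^\perp|$, so that $w\lesssim\delta N$. Insert $g_x=Z+\kappa g$ in (4.5) and project. For small $\alpha$, the second equation gives $|Z'|\le C(|Z|+w+m)$. The first one then gives
$$
|p+bZ|\le\tfrac b4|Z|+C(w+m).
$$
Therefore
$$
|Z|+|Z'|\lesssim|p|+w+m,\qquad \langle Z,p\rangle\le-c|p|^2+C(w+m)|p|. \tag{4.7}
$$
Taking the scalar product of the first equation in (4.5) with $g$, we also find
$$
|\sigma-\lambda+b\kappa|\le\tfrac b4|\kappa|+C\Big(\delta+\frac{|p|+m}{N}\Big). \tag{4.8}
$$

*Step 2: the good set.* Let
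$$
G=\{|\sigma-\lambda|\le2s,\ |p|\le sN,\ m\le sN\},\qquad D=\frac{|p|^2}{N}+N1_{G^c}.
$$
On $G$, (4.5), (4.7) and (4.8) give $|\nabla g|\lesssim sN$. This proves (4.3). It also shows that $|\kappa|,|\omega|\le\alpha/4$ on $G$.

At a point of $G$, let $e(z')=\exp(\omega(t'-t)+\kappa(x'-x))$. The Poincaré inequality for exponential weights gives, for every function $a$,
$$
\inf_{a_0\ \mathrm{constant}}|a-a_0e|\lesssim|a_x-\kappa a|+|a_t-\omega a| .
$$
So $g=a_0e+r$, with $|a_0|\lesssim N$ and $|r|\lesssim|Z|+|Z'|$.

For $W=W_1$ or $W_2$, we have $(\partial_x-\kappa)We=W'(U_x)e$ and $(\partial_t-\omega)We=W'(U_t)e$. By (3.13), $We=c_0e+r'$, with $|c_0|\lesssim\delta$ and $|r'|\lesssim|\nabla U|_{\alpha/2}$. Now $Wg-c_0g=a_0r'+(W-c_0)r$. Together with (4.7), this gives
$$
w\lesssim|\nabla U|_{\alpha/2}N+\delta(|p|+m)\qquad\text{on }G .
$$
Off $G$ we use $w\lesssim\delta N$. From (4.1), (4.6) and (4.7) we obtain
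$$
N_t+\Phi_x+c\frac{|p|^2}{N}\lesssim I[g]+m+\delta N1_{G^c}. \tag{4.9}
$$
This proves (4.2).

*Step 3: the bad set.* Let $\psi=\mathrm{sign}(\sigma-\lambda)\,(|\sigma-\lambda|-s)_+^2$. Where $\psi\ne0$ and $|p|+m\le c's N$, with $c'$ small, (4.8) implies $-\kappa\psi\ge cs|\psi|$. Where $|p|+m>c'sN$, we have $N\le C_s(|p|^2/N+m)$.

Integrating $\partial_x(N\psi)$ over $x>0$ and using (4.6), we get
$$
cs\int N|\psi|\le C\int|\psi|^{1/2}(|p|+m)+C_s\int\Big(\frac{|p|^2}N+m\Big)+(N|\psi|)(t,0).
$$
The last term is $\lesssim(|q|+m)(t,0)$. Indeed, $|\psi|\lesssim|\sigma|$ if $\lambda=0$, and $\Sigma$ is invertible if $\lambda\ne0$. Also $m(t,0)\lesssim\int m\,dx$. By Young's inequality,
$$
\int N1_{G^c}\le C_s\Big(\int\Big(\frac{|p|^2}N+m\Big)+|q|(t,0)\Big).
$$
We integrate (4.9) and take $\delta$ small. This gives (4.4). ∎

For a given wave we always take for $m$ the function
$$
m(z)=\sup_{z'\in\Omega}e^{-|z-z'|}\big(|S|_\alpha+|S_x|_\alpha\big)(z'),
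$$
plus an arbitrarily small positive term. By (3.1), $|||m|||\lesssim|||\,|S|_\alpha+|S_x|_\alpha|||$. Define
$$
\|g\|_*=\sup_{0\le t\le T}\int_0^\infty|g|_{\alpha/2}\,dx+\int_0^T|q|_\alpha(t,0)\,dt+|||m+I[g]|||.
$$
Then (4.4) gives $\iint_\Omega D\le C_s\|g\|_*$, and (3.1) gives $\sup_\Omega|g|_{\alpha/2}\lesssim\|g\|_*$.

### 4.2 Analysis of two waves

We now fix a small value of $s$, as required in the next proof. Smaller values will be used only in (4.14).

**Lemma 4.2.** *Let $g$ be a scalar $i$-wave and $g'$ a scalar $j$-wave. Put $\Psi=g\otimes g'$ if $i\ne j$, and $\Psi=g\wedge g'$ if $i=j$. Then*
$$
|||\,|\Psi|_{\alpha/2}|||\lesssim(\|g\|_*+B[g])\,\|g'\|_* .
$$

*Proof. Step 1: reduction.* The supremum in time is bounded by $C\|g\|_*\|g'\|_*$, and so is the integral over $T-1\le t\le T$.

We regard $\Psi$ as a function of two points. The part of $|\Psi|_{\alpha/2}(z)$ in which one of the points has negative time is bounded by
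$$
Ce^{-\alpha t/2}\big(|g|_{\alpha/2}(0,x)\,|g'|_{\alpha/2}(z)+|g'|_{\alpha/2}(0,x)\,|g|_{\alpha/2}(z)\big).
$$
Its integral is $O(\|g\|_*\|g'\|_*)$. The part in which one of the points has negative abscissa has the same bound, with $e^{-\alpha x/2}$ and $(t,0)$ in place of $e^{-\alpha t/2}$ and $(0,x)$. Its integral is $O(B[g]\|g'\|_*)$.

Let $n(z_1,z_2)$ be the norm of $\Psi$ in the product of the $\alpha$-windows at $z_1$ and $z_2$. Decomposing the remaining part into unit squares, we see that it suffices to prove
$$
\int_{\Omega\times\Omega}e^{-\alpha|z_1-z_2|/4}\,n\ \lesssim\ \|g\|_*\|g'\|_*. \tag{4.10}
$$

*Step 2: different families.* Say $\lambda_i>\lambda_j$, and let $\varphi(y)=\int_y^\infty e^{-\alpha|y'|/4}dy'$. For a fixed time shift $\tau$, differentiate
$$
\iint\varphi(x_1-x_2)\,N(t,x_1)\,N'(t-\tau,x_2)\,dx_1dx_2 ,
$$
where $N'$ is associated with $g'$. By (4.2) and (4.3), the derivative is at most
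$$
-(\lambda_i-\lambda_j-Cs)\iint e^{-\alpha|x_1-x_2|/4}NN'\,dx_1dx_2
$$
plus a remainder. The remainder consists of $\int(I[g]+m+D)\,dx_1+|q|_\alpha(t,0)$ times $C\int N'dx_2$, and of the symmetric term. Its time integral is $O(\|g\|_*\|g'\|_*)$. Integrating in $t$, and then in $\tau$ against $e^{-\alpha|\tau|/4}$, we get (4.10).

*Step 3: same family.* For fixed $z_2$, $\Psi$ is an $i$-wave in the first variable, with values in the window space at $z_2$. The same holds with the variables exchanged. We apply Lemma 4.1 in each variable, with the common majorant
$$
\mathbf m=m(z_1)N'(z_2)+m'(z_1)N(z_2)+N(z_1)m'(z_2)+N'(z_1)m(z_2).
$$
Both applications produce the same function $\mathbf N=(n^2+\mathbf m^2)^{1/2}$. Call $D_1$ and $D_2$ the two dissipations.

Integrate each inequality (4.4) in the other space variable, and add the two along $t_1=t$, $t_2=t-\tau$. Since $I$ is subadditive, we obtain, uniformly in $\tau$,
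$$
\int dt\iint(D_1+D_2+\mathbf m)\,dx_1dx_2\le C_s\|g\|_*\|g'\|_* .
$$
Let $n_1$ be the window norm of the gradient of $\Psi$ in both variables. By (4.3), $n_1\lesssim sn+\mathbf m+D_1+D_2$.

Let $\varpi=e^{-\alpha_0\langle z_1-z_2\rangle}$, where $\langle y\rangle^2=1+y_1^2+y_2^2$. For $s$ small, (4.10) follows from the inequality
$$
\int_{\Omega\times\Omega}\varpi\,n\lesssim\int_{\Omega\times\Omega}\varpi\,n_1, \tag{4.11}
$$
which we now prove.

For fixed $z_1$, the field $\varpi\,(z_2-z_1)/\langle z_2-z_1\rangle$ points out of the convex set $\Omega$. Its divergence in $z_2$ is bounded, and it is at most $-\alpha_0\varpi/2$ when $|z_1-z_2|$ exceeds a constant $R_0$. Since $|\nabla n|\le n_1$, the divergence theorem gives
$$
\int\varpi\,n\lesssim\int\varpi\,n_1+\int_{|z_1-z_2|\le R_0}n .
$$
If $|z_1-z_2|\le R_0$, the Poincaré inequality shows that $\Psi$ differs from a constant by $O(n_1)$ in the window norm. Choose a unit square $\mathcal Q$ lying below $z_1$ and $z_2$, at bounded distance from them. By antisymmetry $\Psi$ has zero mean on $\mathcal Q\times\mathcal Q$, so the constant is $O(n_1)$. Thus $n\lesssim n_1$ at such points, and (4.11) follows. ∎

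### 4.3 Analysis of the boundary

We need a Liouville theorem for the linearized problem
$$
h_t+\xi_1h_x+Lh=0\quad(t\in\mathbb R,\ x>0),\qquad h(t,0,\xi)=0\ \text{ for }\xi_1>0. \tag{4.12}
$$
We extend $h$ by zero to $x<0$, and set $H=\phi*Ph$, $g=\mathcal T_0H$ and $q_i=j_ig_i$. At most one eigenvalue vanishes. If $\lambda_{i_0}=0$, we put
$$
\Phi_0=\langle g_{i_0},q_{i_0}\rangle_\alpha/|g_{i_0}|_\alpha ,
$$
with value $0$ where the denominator vanishes. If no eigenvalue vanishes, we put $\Phi_0=0$.

**Lemma 4.3.** *Let $h$ solve (4.12), with $\|h(t,x)\|\le C_\eta(1+t^2)e^{\eta x}$ for every $\eta>0$.*

1. *$h$ is a polynomial in $t$.*
2. *Assume that $h$ does not depend on $t$. If $\lambda_i\ne0$, then $g_i$ converges, in the window norm, to a constant $g_i^\infty$ as $x\to+\infty$. There are $C_0,X_0>0$, independent of $h$, such that if $g_i^\infty=0$ whenever $\lambda_i<0$, then*
$$
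\int_0^\infty e^{-\alpha_0x}|H|_{\alpha/2}\,dx+C_0\Phi_0(X)\le0\qquad\text{for all }X\ge X_0 .
$$

*Proof.* 1. Let $\tilde h$ be the convolution in time of $h$ with a function whose Fourier transform is in $C_c^\infty(\mathbb R\setminus\{0\})$. It suffices to show that $\tilde h=0$.

As in (3.3), $\tilde h=\mathcal GK\tilde h+\iota$. Here $\iota=-e^{-\nu x/\xi_1}\tilde h(t-x/\xi_1,0,\xi)$ for $x,\xi_1<0$, and $\iota=0$ otherwise. Thus
$$
\tilde h=\gamma RP\tilde h+\hat R\iota,\qquad (1-\chi)P\tilde h=P\hat R\iota .
$$
By Lemma 3.2, on the time frequencies of $\tilde h$ the symbol $(1-\chi)^{-1}$ is bounded and analytic for $|\mathrm{Re}\,\zeta|\le\eta_0$, with some $\eta_0>0$. After a frequency cut-off, it is therefore a convolution in $t$ with a rapidly decreasing kernel, whose values are bounded operators on $L^2(e^{-2\eta x}dx)$ for $0\le\eta\le\eta_0$.

We invert with $\eta=\eta_0$ and estimate with $\eta=0$. With $\varpi=(1+t^2/\tau^2)^{-3}$ we get, uniformly for large $\tau$,
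$$
\int\varpi\,\|\tilde h\|_{L^2_{x,\xi}}^2dt\le C\int\varpi\,\|\iota\|^2_{L^2_{x,\xi}}dt\le C\iint\varpi\,|\xi_1|\,\tilde h(t,0,\xi)^2\,d\xi\,dt .
$$
By the energy identity, the last integral is at most
$$
\int|\varpi'|\,\|\tilde h\|^2_{L^2_{x,\xi}}dt\le\frac3\tau\int\varpi\,\|\tilde h\|^2_{L^2_{x,\xi}}dt .
$$
Taking $\tau$ large gives $\tilde h=0$.

2. The computation leading to (3.5), with $\Gamma=0$, shows that $S_i=\partial_xq_i$ and its derivative decay exponentially. Hence $q_i$ converges exponentially to a constant $q_i^\infty$. If $\lambda_i\neq0$, we invert $j_i$ and get $g_i\to q_i^\infty/\lambda_i$. If $\lambda_{i_0}=0$, (3.11) shows that $\partial_xg_{i_0}\to-q_{i_0}^\infty/b_{i_0}$ exponentially.

Suppose that $q^\infty_{i_0}=0$, or that no eigenvalue vanishes. Then $H$ tends to a constant $g^\infty\in\ker L$. By Lemma 3.1, so does $h=\mathcal R_+\phi*H$. The energy identity reads
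$$
\sum_i\lambda_i(g_i^\infty)^2+\int_{\xi_1<0}|\xi_1|\,h(0,\xi)^2d\xi+2\iint hLh=0 .
$$
By assumption all the terms are nonnegative. So $h(0)=0$ and $Lh=0$, whence $h=0$.

It follows that the solutions under consideration form a space of dimension at most one. For a nonzero element, $q^\infty_{i_0}\ne0$ and $g_{i_0}=-q_{i_0}^\infty x/b_{i_0}+O(1)$. Hence $\Phi_0(X)\to-|q^\infty_{i_0}|\,|1|_\alpha<0$ as $X\to+\infty$. The claim follows by homogeneity. ∎

We now strengthen the a priori assumption to
$$
\mathcal Z(T):=\delta_0+\sup\|f\|+\sup_{t\le T}\|\nabla U(t)\|_{L^1}+B[U_t]+\sum_i\big(\|\mathbf v_i\|_*+\|\mathbf w_i\|_*\big)\le\delta. \tag{4.13}
$$

**Proposition 4.1.** *If (4.13) holds and $\delta$ is small, every admissible variation $H$, with $g=\mathcal TH$, satisfies*
$$
\sup_{t\le T}\|H(t)\|_{L^1}+B[H]+\sum_i\|g_i\|_*\lesssim\mathcal D .
$$

*Proof. Step 1: interior estimate.* Let $\mathcal X=\sum_i\|g_i\|_*$, which is finite. For $j\ne i$ we have $|\Xi_j[g_i]|_{\alpha/2}\lesssim|\mathbf v_j|_{\alpha/2}|g_i|_{\alpha/2}$. For $j=i$ we use the identity
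$$
\Xi_i[g_i]=(1\otimes\Sigma_i)(\mathbf v_i\wedge g_i)+g_i\wedge(\mathbf e_i-\mathbf w_i),
$$
which follows from (3.18). Lemma 4.2, (3.17) and (3.18) then give
$$
|||I[g_i]|||\lesssim\delta(\mathcal X+B[H]).
$$

The last two terms in (3.15) are the value of the bilinear map $(a,h)\mapsto\mathcal T'(\mathcal T^{-1}a)\mathcal T^{-1}h$ on the tensor
$$
\mathbf w\otimes g+(\mathbf v+\mathbf c)\otimes\Sigma g=\big(\mathbf v\otimes\Sigma g-\Sigma\mathbf v\otimes g\big)+\mathbf e\otimes g+\mathbf c\otimes\Sigma g .
$$
This tensor has rank at most two. By its singular value decomposition and (3.13), these two terms and their $x$ derivative are bounded by $C\sum_iI[g_i]$. With (3.7) and (3.9), we get $|||m|||\lesssim\mathcal D+B[H]+\delta\mathcal X$.

The boundary fluxes integrate to $O(B[H])$. We now integrate (4.4) in time, use (3.9) to change the window, and absorb $\delta\mathcal X$. This gives
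$$
\sup_t\|H(t)\|_{L^1}+\mathcal X\lesssim\mathcal D+B[H].
$$

*Step 2: consequences of a failure of the boundary estimate.* It remains to prove $B[H]\lesssim\mathcal D$. If this fails for every choice of $\delta$, there is a sequence of solutions, final times and admissible variations along which $\delta\to0$, $\mathcal D\to0$ and $B[H]=1$. We omit the index of the sequence.

By Step 1, $\mathcal X\lesssim1$. The only contribution to $m$ that does not tend to zero comes from the term $e^{-\theta|x|}\{H\}$ in (3.7). Therefore the quantities
$$
\iint_{x>X}\big(I[g_i]+m+\delta D\big),\qquad \int_X^\infty N(0,x)\,dx,\qquad \int_0^Tm(t,X)\,dt
$$
are at most $Ce^{-cX}+o(1)$. We draw three conclusions.

First, $|N_x|\lesssim sN+D$, and $s$ may be taken arbitrarily small. Gronwall's lemma in $x$ gives $\int_0^TN(t,x)\,dt\le C_se^{Csx}$. Hence, for every integer $l\ge1$,
$$
\limsup\iint_\Omega e^{-x/l}|H|_\alpha\le C_l. \tag{4.14}
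$$

Second, let $\lambda_i<0$. Multiply (4.2) by the function that is $0$ for $x<X$, $1$ for $x>2X$ and affine in between. Using (4.3), we get
$$
\limsup\int_0^T\!\!\int_X^{2X}|g_i|_\alpha\,dx\,dt\lesssim1\qquad(X\ge1). \tag{4.15}
$$

Third, define $\Phi_0$ as before, with the present $g_{i_0}$ and $q_{i_0}$. Then $|\Phi-\Phi_0|\lesssim m$. Integrating (4.2) over $x>X$ gives $\int_0^T\Phi_0(t,X)\,dt\ge-Ce^{-cX}-o(1)$. We fix $X\ge X_0$ so large that
$$
\mathsf a(t)=\Big(\int_0^\infty e^{-\alpha_0x}|H|_{\alpha/2}(t,x)\,dx+C_0\Phi_0(t,X)\Big)_+
$$
eventually satisfies $\int_0^T\mathsf a\ge1/2$.

*Step 3: compactness.* Let $\varsigma$ be the measure on $[0,T]$ that has unit atoms at $0$ and $T$ and density
$$
\mathcal D^{-1}\!\int\mathfrak a\,dx+\sum_{l\le\bar l}\Big(\frac{2^{-l}}{C_l}\int_0^\infty e^{-x/l}|H|_\alpha\,dx+2^{-l/2}\sum_{\lambda_i<0}\int_{2^l}^{2^{l+1}}|g_i|_\alpha\,dx\Big).
$$
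If $\bar l\to\infty$ slowly enough along the sequence, its mass is bounded, by (4.14) and (4.15). By Fubini's theorem there is $\bar t\in[0,T]$ with
$$
0<\int\frac{d\varsigma(t)}{1+(t-\bar t)^2}\lesssim\mathsf a(\bar t). \tag{4.16}
$$

Translate $\bar t$ to $0$ and divide $H$ by $\mathsf a(\bar t)$. By (4.16), the normalized data density is $O(\mathcal D(1+t^2))$. By (3.9), the normalized $H$ and $\nabla H$ are eventually bounded by $C_\eta(1+t^2)e^{\eta x}$, for every $\eta>0$.

Along a subsequence, $T-\bar t\to T_\infty\in[0,\infty]$ and $H$ converges, locally uniformly and in the window norms. We still call $H$ the limit. By (3.8), $H=\phi*Ph$ with $h=\mathcal R_+\phi*H$. The damping terms in the equation for $h$ cancel, so $h$ solves (4.12) for $t<T_\infty$. The limit also satisfies $\mathsf a(0)=1$.

Suppose that $T_\infty=\infty$. By Lemma 4.3, $H$ is a polynomial in $t$. By (4.16) and Fatou's lemma, $(1+t^2)^{-1}e^{-x}|H|_\alpha$ is integrable on $\mathbb R\times\mathbb R_+$, so $H$ and $h$ do not depend on $t$. Again by (4.16), the series $\sum_l2^{-l/2}\int_{2^l}^{2^{l+1}}|g_i|_\alpha dx$ converges when $\lambda_i<0$. Hence $g_i^\infty=0$ for these $i$. Lemma 4.3 gives $\mathsf a(0)=0$, a contradiction.

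Suppose that $T_\infty<\infty$. The atom at $T$ in (4.16) shows that $\mathsf a(\bar t)$ is bounded below. So the limit $H$ is bounded in $L^1\cap L^\infty$ uniformly in time, and $e^{-\alpha_0x}|H|$ is integrable over $t<T_\infty$. Continue $h$ as a solution of (4.12) for $t>T_\infty$. Its $L^2$ norm does not increase, so $h=\mathcal R_+\phi*\phi*Ph$ is bounded. By Lemma 4.3, $h$ does not depend on $t$. Integrability then forces $H=0$, which contradicts $\mathsf a(0)=1$. ∎

### 4.4 Conclusion of the proof of Theorem 2.1

Assume (4.13). Proposition 4.1, applied to $U_t$, gives
$$
\sup_t\|U_t(t)\|_{L^1}+B[U_t]+\sum_i\|\mathbf w_i\|_*\lesssim\delta_0 .
$$
In particular $\delta_1\lesssim\delta_0$.

Next we estimate $\mathbf v$. If $\lambda_j\ne0$, then (3.18) gives $B[\mathbf v_j]\lesssim\delta$. Of two distinct families, at least one has $\lambda_j\ne0$, so Lemma 4.2 applies to $\mathbf v_i\otimes\mathbf v_j$ for $i\ne j$. Also $\Xi_i[\mathbf v_i]=\mathbf v_i\wedge(\mathbf e_i-\mathbf w_i)$ and $\Sigma_i\mathbf v_i=\mathbf e_i-\mathbf w_i$. Hence $|||I[\mathbf v_i]|||\lesssim\delta^2$.

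The first two terms on the right of (3.19) correspond, as in Step 1 above, to the tensor
$$
\mathbf w\wedge(\mathbf v+\mathbf c)=\mathbf v\wedge\Sigma\mathbf v+\mathbf e\wedge\mathbf v+\mathbf w\wedge\mathbf c .
$$
They contribute $O(\delta^2)$ to $|||m|||$. The other terms in (3.19), the initial values and the boundary fluxes contribute $O(\delta_1)$. By (4.4),
$$
\sup_t\int_0^\infty|\mathbf v|_\alpha\,dx\lesssim\delta_0+\delta^2 .
$$

By (3.17), the same bound holds for $U_x=\mathcal T^{-1}(\mathbf v+\mathbf c)$. We have $U_x=0$ for $x<-1$, and $U_{xt}$ is controlled by (3.9). So the bound extends to $\|U_x(t)\|_{L^1}$, to $\int_0^\infty|U_x|_{\alpha/2}dx$, and hence to $\|\mathbf v_i\|_*$. Finally, (3.4) gives $\sup\|f\|\lesssim\sup_t\|U_x(t)\|_{L^1}+\delta_0$. We have shown that, for all small $\delta$,
$$
\mathcal Z(T)\le\delta\quad\Longrightarrow\quad\mathcal Z(T)\le C_1(\delta_0+\delta^2).
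$$

On the other hand, $\mathcal Z(1)\le C_2\delta_0$, and $\mathcal Z(T+1)\le C_2\mathcal Z(T)$ as long as $\mathcal Z(T)$ is small. Indeed, the suprema in time are controlled by local existence and by Gronwall's lemma applied to (3.9) with $H=U_t$. The time integrals over a unit interval are bounded by these suprema. We may assume $C_1,C_2\geq1$. Taking $\delta=2C_1C_2\delta_0$, induction gives $\mathcal Z(T)\le2C_1\delta_0$ for every integer $T$, provided that $\delta^2\le\delta_0$. So the solution is global.

For small constant $y$ we have $\mathcal U_{\mathbb R}[y,0]=\mathcal M(y)$. By (3.2), (3.4) and (3.10),
$$
\|f(z)-\mathcal M(\bar U(z))\|\lesssim\{\nabla U\}(z)+[\iota](z).
$$
This proves (2.2).

To prove (2.3), we may assume by causality that the boundary data agree after time $t$. Interpolate linearly the three functions $Pf_0$, $f_0-\mathcal M(Pf_0)$ and $f_b$. The size remains small along the path. Moreover $\|\dot f_0\|\lesssim\|f_0-\tilde f_0\|$ pointwise. Propositions 3.1 and 4.1 give $\|\dot f(t)\|_1\lesssim\|\dot f_0\|_1+\|\dot f_b\|_1$, and we integrate along the path.

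Finally, $B[U_t]$ is bounded independently of $T$. Hence $\bar U(t)$ converges locally uniformly as $t\to+\infty$. The term $\iota_+$ converges too, because $f_b$ has a limit. By (3.2) and (3.4), $f(t)$ converges locally uniformly to a steady solution with incoming datum $f_b(+\infty)$. By (2.2) and Fatou's lemma, this solution tends to a Maxwellian as $x\to+\infty$. ∎

## 5 The hydrodynamic limit

Return to the original variables and set $u^\varepsilon(t,x)=u_*+\bar U(t/\varepsilon,x/\varepsilon)$, where $\ker L$ is identified with the space of conserved quantities. We have $\mathrm{Osc}\,a\le2\,\mathrm{TotVar}\,a$ and $\|a\|_1\le\int\|a\|+\mathrm{TotVar}\,a$. So parts 1, 2 and 5 of Theorem 1.1 follow from Theorem 2.1.

### 5.1 Convergence

Let $h$ be the difference of two small solutions of (2.1). Integration along characteristics and Gronwall's lemma give
$$
\|h(t,x)\|\lesssim e^{Ct}\Big(\sup_ye^{-\theta|x-y|}\|h(0,y)\|+e^{-\theta x}\sup_{t'\le t}\|h_b(t')\|\Big).
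$$
In the original variables, data at distance greater than $\hat\lambda t$, with $\hat\lambda=2C/\theta$, thus have an exponentially small influence as $\varepsilon\to0^+$. This has three consequences.

- We may assume that $u_0$ is constant for large $x$.
- By truncating the data, the stability estimate localizes to domains of dependence.
- Letting the boundary recede to $-\infty$, we obtain solutions on the whole line that satisfy the same estimates.

By Helly's theorem, $u^\varepsilon\to u$ in $L^1$ along some sequence, locally uniformly in time. The conservation laws and the $H$-theorem show that $u$ solves (1.2). We prove that the whole family converges. The scheme is the local error formula of [9] and [5], with a subadditivity argument in place of the solution of Riemann problems.

*Step 1: the error formula.* Let $F^\varepsilon_t(\tau)$ be the solution at time $t+\tau$ that starts from $M[u(t)]$ at time $t$. Put
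$$
\Delta(t,\tau)=\limsup_{\varepsilon\to0^+}\int_0^\infty\|F_t^\varepsilon(\tau)-M[u(t+\tau)]\|_{M_*}dx .
$$
Then $\Delta(t,\tau)\lesssim\tau$. We apply (2.3) at the points of a partition of $[0,T]$ with step $\tau$, and we average over the translates of the partition. This gives
$$
\limsup_{\varepsilon\to0^+}\sup_{t\le T}\|u^\varepsilon(t)-u(t)\|_{L^1}\lesssim\tau+\int_0^T\frac{\Delta(t,\tau)}\tau\,dt .
$$
So it suffices to show that $\Delta(t,\tau)=o(\tau)$ for almost every $t$.

We use the structure of $BV$ functions ([9, Ch. 2], [1, Ch. 3]) and the Lipschitz continuity of $u$ in time. For almost every $t$, the datum $F_b$ is continuous at $t$ and the following holds. For every $x\ge0$, the functions $u(t+\tau t',x+\tau x')$ converge as $\tau\to0^+$, in $L^1_{loc}(dx')$ and uniformly for $t'\in[0,1]$, to a profile $\mathbf j$. If $x>0$, the profile is a constant or a single travelling jump. If $x=0$, it is the constant $u(t,0^+)$. We fix such a time $t$.

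*Step 2: the profiles.* Let $F$ solve (1.1) with $\varepsilon=1$ and initial datum $M[\mathbf j(0)]$. If $x>0$ we work on the whole line. If $x=0$ we work on the half line, with the constant boundary datum $F_b(t)$. Let $\varrho(\tau')$ be the distance between $F(\tau')$ and $M[\mathbf j(\tau')]$ in the norm $\|\cdot\|_1$, applied to the corresponding perturbations.

Along the chosen sequence, $F^\varepsilon_t(\tau)\to M[u(t+\tau)]$, by (2.3). Localized stability, (2.2) and scaling give $\limsup\varepsilon\varrho(\tau/\varepsilon)=o(\tau)$ along that sequence. Hence $\liminf\varrho(\tau')/\tau'=0$ as $\tau'\to\infty$.

The profile $\mathbf j(l\tau')$ is a translate of $\mathbf j(0)$. Applying (2.3) repeatedly, we get $\varrho(l\tau'+r)\lesssim l\varrho(\tau')+r+1$ for integers $l\ge1$. Therefore
$$
\lim_{\tau'\to\infty}\varrho(\tau')/\tau'=0. \tag{5.1}
$$
We now use localized stability again, this time for arbitrary $\varepsilon\to0^+$. It shows that the interval of radius $\hat\lambda\tau$ around $x$ contributes $o(\tau)$ to $\Delta(t,\tau)$.

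*Step 3: intervals of small variation.* Given $\eta>0$, choose points $0=x_0<\dots<x_n<x_{n+1}=\infty$ such that $u(t)$ has total variation $\eta_l\le\eta$ on $(x_l,x_{l+1})$.

Consider the domain of determinacy of this interval. There, every limit of $F_t^\varepsilon$ coincides with a limit $a$ of whole line solutions, whose datum is $u(t)$ extended by constants. Stability and translation invariance give $\mathrm{TotVar}\,a\lesssim\eta_l$. In particular, $a$ stays within $O(\eta_l)$ of a constant state $\bar u$.

The difference of two such limits solves the linear hyperbolic system with matrix $D\mathbf f(\bar u)$, with zero datum and with a source of mass $O(\eta_l^2)$ per unit time. Its $L^1$ norm at time $\tau$ is thus $O(\tau\eta_l^2)$. Summing over $l$ and using Step 2, we get $\limsup_{\tau\to0^+}\Delta(t,\tau)/\tau\lesssim\eta$. Since $\eta$ is arbitrary, part 3 of Theorem 1.1 is proved.

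### 5.2 The boundary condition

Let $t$ be as above, let $\bar u=u(t,0^+)$, and let $F$ be the half line solution of Step 2. By Theorem 2.1, $F$ converges for large times to a Knudsen layer $F_\infty$ with incoming datum $F_b(t)$. Call $M[u_\infty]$ its end state.

Integrate the conservation laws over $[0,\tau']\times[X,\infty)$, divide by $\tau'$, and use (5.1). We find that the flux of $F_\infty$ at $X$ equals $\mathbf f(\bar u)$. Letting $X\to\infty$ gives $\mathbf f(u_\infty)=\mathbf f(\bar u)$.

By convexity and (5.1),
$$
\int_X^\infty\!\!\int\big(F\log F-M[\bar u]\log M[\bar u]\big)(\tau')\,d\xi\,dx\ge-C\varrho(\tau')=-o(\tau').
$$
The $H$-theorem on the same domain therefore gives $\int\xi_1F_\infty\log F_\infty(X)\,d\xi\ge\mathbf q(\bar u)$. Letting $X\to\infty$ gives $\mathbf q(u_\infty)\ge\mathbf q(\bar u)$. This proves (1.4) and completes the proof of Theorem 1.1. ∎

### 5.3 Proof of Lemma 3.1

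We follow the $L^2$–$L^\infty$ method of Vidav [29] and Guo [17]. Put $K_\gamma=K-\gamma P$.

*Step 1: compactness.* For $a,b\in C_c^\infty$ and a scalar function $g(t,x)$, the change of variable $y=\xi_1\tau$ gives
$$
\int b\,\mathcal G(ag)\,d\xi=\mathsf k*g,\qquad \mathsf k(\tau,y)=\frac1\tau\int(abe^{-\nu\tau})(y/\tau,\xi_2,\xi_3)\,d\xi_2d\xi_3\quad(\tau>0).
$$
For small $\theta$, the kernel $\mathsf k$ belongs to $L^1(e^{2\theta|z|}dz)$. In that space it can be approximated by elements of $C_c^\infty(\{\tau>0\})$.

Let $K_1$ and $K_2$ be each equal to $P$ or to $K_\gamma$, and let $\eta>0$. By (C2), $K_1\mathcal GK_2f$ differs by at most $\eta[f]$ from a finite sum of terms
$$
a(\xi)\ \mathsf k*\!\int bf\,d\xi,\qquad a,b,\mathsf k\in C_c^\infty .
$$

*Step 2: $\mathcal C$ is the identity.* The function $y=f-\iota$ solves $(\partial_t+\xi_1\partial_x+L+\gamma P)y=K_\gamma\iota$ for $x\in\mathcal O$, with zero incoming data. Multiply by $y\,e^{-2\theta'|z-z'|}$, with $\theta'=c\gamma$. By (C1), the derivatives of the weight are absorbed by $L+\gamma P$, and the boundary term has the right sign. For $2\theta<\theta'$ we obtain $|f|_{\theta'}\lesssim[\iota]$, where the window norm is taken with values in $L^2_\xi$.

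Next, $K_\gamma f=K_\gamma\iota+1_{\mathcal O}K_\gamma\mathcal GK_\gamma f$. Step 1 gives
$$
\|K_\gamma f\|\le C[\iota]+\eta[f]+C_\eta|f|_{\theta'} .
$$
Since $[f]\lesssim[\iota]+[K_\gamma f]$, a small $\eta$ yields $[f]\lesssim[\iota]$, and hence uniqueness. The same estimate holds with $2\theta$ in place of $\theta$.

If $\iota$ is bounded and vanishes in the distant past, a solution is obtained by iteration. The general case follows by truncating $\iota$ and using the estimate with $2\theta$.

*Step 3: $\mathcal C$ is the convolution with $\phi*\phi$.* Let $\hat R_{\mathcal O}=(1-1_{\mathcal O}\mathcal GK_\gamma)^{-1}$ be the operator of Step 2. The equation becomes
$$
f=\hat R_{\mathcal O}\iota+\gamma\hat R_{\mathcal O}1_{\mathcal O}\mathcal G(1-\mathcal C)Pf .
$$
We have $\hat R_{\mathcal O}=1+\hat R_{\mathcal O}1_{\mathcal O}\mathcal GK_\gamma$. So the macroscopic part of the last term is bounded by a constant, independent of $\phi$, times
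$$
[P\mathcal GP(1-\mathcal C)Pf]+[K_\gamma\mathcal GP(1-\mathcal C)Pf].
$$
By Step 1, this is an arbitrarily small multiple of $[Pf]$ when $\phi\ge0$ is supported close enough to the origin. A Neumann series then determines $Pf$, and hence $f$, with $[f]\lesssim[\iota]$. ∎
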